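\documentclass[12pt, a4paper]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\title[Absolute profinite solitude in top dimension]
{Absolute profinite solitude of higher rank lattices in top dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E40, 20E18, 20J06}
\keywords{profinite rigidity, lattices, thin groups, Steinberg module}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bU}{\mathbf{U}}
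\newcommand{\bV}{\mathbf{V}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\vhd}{vhd}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\begin{abstract}
We prove that a Zariski dense subgroup of infinite index in an irreducible higher rank lattice has smaller homological dimension than the lattice, except possibly when the rational and the real rank both equal two. We deduce unconditional solitude theorems that hold among all finitely generated residually finite groups. For instance, noncocompact lattices in \(E_8(\C)\), \(F_4(\C)\), \(E_{8(8)}\), \(F_{4(4)}\), and \(\Sp(n,\R)\) with \(n \ge 3\) are determined up to commensurability by their profinite completion and their dimension. So are all Chevalley groups of rank at least three over locally determined number fields.
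\end{abstract}

\maketitle

\section{Introduction}

A basic question in profinite rigidity asks how much of a higher rank lattice \(\Gamma\) can be recovered from its finite quotients. Write ``\(\approx\)'' for abstract commensurability. Following Kammeyer~\cite{Kam}, we call \(\Gamma\) \emph{absolutely solitary} if \(\widehat{\Delta} \approx \widehat{\Gamma}\) implies \(\Delta \approx \Gamma\) for all finitely generated residually finite groups \(\Delta\). This property was studied for lattices in simple Lie groups in~\cite{Kam}, for Chevalley groups by Kammeyer--Spitler~\cite{KS}, and for general arithmetic groups by Baumann--Kammeyer~\cite{BK}. In all three papers, absolute solitude is obtained only under the following assumption, which goes back to Platonov--Tavgen~\cite[Problem~2]{PT}.

\begin{conjecture*}
Let \(\Lambda\) be an arithmetic group with the congruence subgroup property (CSP). If the inclusion of a finitely generated subgroup \(\Delta \le \Lambda\) induces an isomorphism of profinite completions, then \(\Delta = \Lambda\).
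\end{conjecture*}

A counterexample would be \emph{thin}, that is, Zariski dense and of infinite index. We show that thin subgroups are detected by their dimension, so that the conjecture can be traded for one numerical invariant.

The \emph{homological dimension} of a group \(\Delta\) is the supremum of all \(j\) such that \(H_j(\Delta;M) \neq 0\) for some \(\Z\Delta\)-module \(M\). If \(\Delta\) is virtually torsion-free, we write \(\vhd \Delta\) for the homological dimension of a torsion-free subgroup of finite index. For groups virtually of type \(FP\), this is the virtual cohomological dimension~\cite{Bieri}. In particular, an arithmetic subgroup \(\Gamma\) of a semisimple \(\Q\)-group \(\bG\) with symmetric space \(X\) has \(\vhd \Gamma = \vcd \Gamma = \dim X - \rank_\Q \bG\) by Borel--Serre~\cite{BS}.

\begin{definition*}
A lattice \(\Gamma\) is \emph{absolutely solitary in top dimension} if every finitely generated residually finite group \(\Delta\) with \(\widehat{\Delta} \approx \widehat{\Gamma}\) is virtually torsion-free and satisfies \(\vhd \Delta \le \vcd \Gamma\), with equality only if \(\Delta \approx \Gamma\).
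\end{definition*}

A number field \(k\) is \emph{locally determined} if its finite adele ring \(\A^f_k\) determines it among number fields. Galois extensions of \(\Q\) and fields of degree at most six have this property~\cite{Klingen}.

\begin{theorem} \label{thm:chevalley}
Let \(\bG\) be a split, simply connected, almost simple group of rank \(r\) over a number field \(k\). If \(k\) is \(\Q\) or imaginary quadratic, assume \(r \ge 3\). Let \(\Delta\) be a finitely generated residually finite group with \(\widehat{\Delta} \approx \widehat{\bG(\mathcal{O}_k)}\). Then \(\Delta\) is virtually torsion-free and
\[ \vhd \Delta \le \vcd \bG(\mathcal{O}_k). \]
Equality holds if and only if \(\Delta \approx \bG(\mathcal{O}_l)\) for a number field \(l\) with \(\A^f_l \cong \A^f_k\). In particular, \(\bG(\mathcal{O}_k)\) is absolutely solitary in top dimension if \(k\) is locally determined.
\end{theorem}

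In the next theorem, Lie groups are connected and linear.

\begin{theorem} \label{thm:lattices}
Every noncocompact lattice in \(E_8(\C)\), \(F_4(\C)\), \(E_{8(8)}\), \(F_{4(4)}\), or \(\Sp(n,\R)\) with \(n \ge 3\) is absolutely solitary in top dimension.
\end{theorem}

For \(E_8(\C)\), \(F_4(\C)\), and \(\Sp(n,\R)\), this is an unconditional counterpart of~\cite[Theorems~1 and~4]{Kam}. The lattices in \(E_{8(8)}\) are not absolutely solitary, and neither are those in \(F_{4(4)}\) if lattices in \(F_{4(-20)}\) have CSP~\cite[Theorem~2]{Kam}. The competing lattices, however, have dimension \(108\) and \(15\) instead of \(120\) and \(24\).

Both theorems rest on the following result, which makes no assumption on finite generation or finite quotients.

\begin{theorem} \label{thm:thin}
Let \(\bG\) be a connected almost \(\Q\)-simple \(\Q\)-group and let \(\Gamma \le \bG(\Q)\) be an arithmetic subgroup. Assume that either
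\begin{enumerate}[label=(\roman*),leftmargin=9mm]
\item \(\rank_\R \bG \ge 2\) and \(\rank_\Q \bG < \rank_\R \bG\), or
\item \(\rank_\Q \bG = \rank_\R \bG \ge 3\).
\end{enumerate}
Then every Zariski dense subgroup \(\Delta \le \Gamma\) of infinite index satisfies \(\vhd \Delta < \vcd \Gamma\).
\end{theorem}

By Margulis arithmeticity, this covers all irreducible higher rank lattices except those whose rational and real rank both equal two. For these groups, it proves the conjecture for all subgroups \(\Delta\) with \(\vhd \Delta = \vcd \Lambda\).

For cocompact lattices, Theorem~\ref{thm:thin} follows from Strebel's theorem on Poincar\'e duality groups~\cite{Strebel}. Wilton~\cite[Theorem~5.2]{Wilton} extends Strebel's theorem to groups \(\Gamma\) for which the top cohomology with coefficients in \(\Z\Gamma\) is a finitely generated abelian group. For noncocompact lattices that cohomology has infinite rank, and the hypotheses of Theorem~\ref{thm:thin} become relevant. Without Zariski density, the intersection of \(\Gamma\) with a minimal parabolic \(\Q\)-subgroup is a counterexample. In rank one, so is any nonabelian free subgroup of infinite index in \(\SL_2(\Z)\). For discrete subgroups of infinite covolume, Connell--McReynolds--Wang~\cite{CMW} obtain bounds of the form \(\dim X - c \cdot \rank_\R \bG\) with \(c \ge 1/8\) by analytic methods. In case~(ii), our bound is \(\dim X - \rank_\R \bG - 1\).

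Our results have two limits. We do not decide the conjecture, since we say nothing about groups \(\Delta\) of smaller dimension. Nor do we reach \(\SL_3\), \(\Sp_4\), and \(G_2\) over \(\Q\) and over imaginary quadratic fields, which leaves out the lattices of type \(G_2\) in~\cite{Kam}.

\medskip
We now describe the method. By Borel--Serre duality, a top dimensional homology class of \(\Delta\) is a modular symbol~\cite{AR}, meaning a function on the apartments of the rational Tits building. It has finite support modulo \(\Delta\) on every \(\Gamma\)-orbit. Following Reeder~\cite{Reeder}, we restrict it to Levi subgroups, and finiteness of the support then forces \(\Delta\) to meet these subgroups nontrivially. The Solomon--Tits theorem shows that this happens for a Zariski dense family of Levi subgroups of a single parabolic subgroup. Comparing them produces unipotent elements of \(\Delta\), from the anisotropic kernel in case~(i) and from two commuting Levi factors in case~(ii). We obtain a horospherical lattice in \(\Delta\), and known arithmeticity theorems~\cite{Venky,BM} finish the proof.

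The next two sections deduce Theorems~\ref{thm:chevalley} and~\ref{thm:lattices} from Theorem~\ref{thm:thin}. The last two sections prove Theorem~\ref{thm:thin}.

\section{Proof of Theorem~\ref{thm:chevalley}} \label{sec:chevalley}

We use Spitler's theorem~\cite[Theorem~7.1]{Spitler} in the form given in~\cite[Section~4]{KS} and~\cite[Section~2]{BK}. Let \(\bG\) be a simply connected, absolutely almost simple \(k\)-group of higher rank with CSP, and let \(\Gamma \le \bG(k)\) be arithmetic. Let \(\Delta\) be finitely generated and residually finite with \(\widehat{\Delta} \approx \widehat{\Gamma}\). Then there are
\begin{itemize}[leftmargin=7mm]
\item a number field \(l\) and a simply connected \(l\)-group \(\bH\), with an isomorphism \(\A^f_l \cong \A^f_k\) over which \(\bH\) and \(\bG\) become isomorphic,
\item an arithmetic subgroup \(\Lambda \le \bH(l)\), and
\item an embedding \(\Delta_0 \le \Lambda\) of a finite index subgroup \(\Delta_0 \le \Delta\).
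\end{itemize}
If \(\bH\) has CSP, the embedding induces an isomorphism \(\widehat{\Delta_0} \cong \widehat{\Lambda}\). In that case \(\Lambda\) lies in the \(p\)-adic closure of \(\Delta_0\), so \(\Delta_0\) is Zariski dense in \(\operatorname{Res}_{l/\Q} \bH\) by Borel density. In all cases, \(\Delta\) is virtually torsion-free and \(\vhd \Delta \le \vcd \Lambda\).

Now let \(\bG\) be as in Theorem~\ref{thm:chevalley} and put \(\Gamma = \bG(\mathcal{O}_k)\). It has CSP by~\cite{Matsumoto,Serre}, so the above applies. The fields \(k\) and \(l\) have the same signature~\cite[Theorem~III.1.4]{Klingen}. The group \(\bH\) splits at all finite places of \(l\), so it is an inner form by the Chebotarev density theorem.

We claim that \(\vcd \Lambda < \vcd \Gamma\) unless \(\bH\) splits over \(l\). For a real place \(v\) of \(l\), let \(I_v\) be the set of non-distinguished vertices in the Tits index of \(\bH\) over \(l_v\). Let \(n_v\) be the number of positive roots in the root subsystem spanned by \(I_v\). Compared with the split real form, the real rank of \(\bH(l_v)\) drops by \(|I_v|\), and the dimension of a maximal unipotent subgroup drops by \(n_v\). By the Iwasawa decomposition, the dimension of the symmetric space drops by \(|I_v| + n_v\).

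Varieties of parabolic subgroups satisfy the Hasse principle~\cite[Satz~4.3.3]{Harder}, see also~\cite{Borovoi}. Hence a vertex is distinguished over \(l\) if it lies in no \(I_v\), and so \(r - \rank_l \bH \le \sum_v |I_v|\). We obtain
\[ \vcd \Gamma - \vcd \Lambda = \sum_v (|I_v| + n_v) - (r - \rank_l \bH) \ \ge\ \sum_v n_v. \]
The right hand side is positive unless all \(I_v\) are empty, and then \(\bH\) splits. This proves the claim.

It remains to consider the case that \(\bH\) splits. Then \(\Lambda \approx \bG(\mathcal{O}_l)\) has CSP and \(\vcd \Lambda = \vcd \Gamma\). The group \(\operatorname{Res}_{l/\Q} \bH\) has \(\Q\)-rank \(r\) and real rank \(rm\), where \(m\) is the number of infinite places of \(k\). If \(m \ge 2\), then Theorem~\ref{thm:thin}\,(i) applies. If \(m = 1\), then \(r \ge 3\) and Theorem~\ref{thm:thin}\,(ii) applies. Thus \(\vhd \Delta = \vcd \Gamma\) forces \(\Delta_0\) to have finite index in \(\Lambda\). Conversely, \(\Delta \approx \bG(\mathcal{O}_l)\) implies \(\vhd \Delta = \vcd \Gamma\) by equality of signatures.

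\section{Proof of Theorem~\ref{thm:lattices}}

Let \(\Gamma\) be a noncocompact lattice in one of the four exceptional groups. By Margulis arithmeticity, \(\Gamma \approx \bG(\mathcal{O}_k)\), where \(k\) is imaginary quadratic in the complex cases and \(k = \Q\) in the real cases. The group \(\bG\) is simply connected, equals its own automorphism group, and splits at the infinite place of \(k\). By the Hasse principle~\cite[Theorem~6.6]{PR}, it splits over \(k\); compare~\cite[Sections~2 and~3]{Kam}. Since \(k\) is locally determined, Theorem~\ref{thm:chevalley} applies.

Now let \(\Gamma \le \Sp(n,\R)\) be noncocompact with \(n \ge 3\). Then \(\Gamma \approx \bG(\Z)\) for an isotropic \(\Q\)-form \(\bG\), which has CSP but need not be split. Given \(\Delta\), let \(\bH\), \(\Lambda\), and \(\Delta_0\) be as in Section~\ref{sec:chevalley}. The Galois cohomology argument in~\cite[Section~5]{Kam}, which does not use the conjecture, shows that \(\bH \cong \bG\) over \(\Q\). Hence \(\Lambda \approx \Gamma\), and \(\Delta_0\) is Zariski dense in \(\bH\). Either \(\rank_\Q \bG < n\) or \(\rank_\Q \bG = n \ge 3\). So Theorem~\ref{thm:thin} shows that \(\vhd \Delta = \vcd \Gamma\) implies \(\Delta \approx \Gamma\).

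\section{Proof of Theorem~\ref{thm:thin}\,(i)} \label{sec:first}

We begin with preparations that serve for both parts of the theorem. After passing to finite index subgroups, we may assume that \(\Gamma\) is torsion-free and lies in the identity component of \(\bG(\R)\). The group \(\Delta\) remains Zariski dense because \(\bG\) is connected. Put \(r = \rank_\Q \bG\) and \(d = \vcd \Gamma\). We suppose that \(H_d(\Delta;M) \ne 0\) for some \(\Z\Delta\)-module \(M\), and we have to show that \(\Delta\) has finite index in \(\Gamma\).

Let \(\St\) be the Steinberg module, that is, the reduced homology in degree \(r-1\) of the Tits building of \(\bG\) over \(\Q\). By~\cite[Section~11.4]{BS}, the group \(\Gamma\) is of type \(FP\) and \(H^d(\Gamma;\Z\Gamma) \cong \St\). Dualizing a resolution of length \(d\) by finitely generated projective modules gives \(H_d(\Gamma;A) \cong \Hom_\Gamma(\St,A)\) for every \(\Z\Gamma\)-module \(A\). So Shapiro's lemma provides a nonzero \(\Gamma\)-homomorphism \(\varphi \colon \St \to \Z\Gamma \otimes_{\Z\Delta} M\).

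Let \(f \colon \St \to M\) be the component of \(\varphi\) in \(1 \otimes M\). Then \(f\) is \(\Delta\)-equivariant and
\[ \varphi(s) = \sum_{\Delta\gamma \in \Delta \backslash \Gamma} \gamma^{-1} \otimes f(\gamma s) \]
is a finite sum. Hence \(f \ne 0\), and for each \(s \in \St\) and each subgroup \(H \le \Gamma\),
\begin{equation} \label{eq:finite}
\{\gamma \in H : f(\gamma s) \ne 0\} \ \text{ is a finite union of cosets } (\Delta \cap H)\gamma.
\end{equation}
If \(r = 0\), then \(\St = \Z\), and~\eqref{eq:finite} says that \(\Delta\) has finite index. From now on, let \(r \ge 1\).

We use the theorem of Benoist--Miquel~\cite{BM}, which for subgroups of arithmetic groups builds on work of Raghunathan and Venkataramana~\cite{Venky}. It says that a discrete Zariski dense subgroup of a semisimple real algebraic group of real rank at least two is a lattice if it contains an irreducible lattice of a nontrivial horospherical subgroup. Here \emph{irreducible} means that the lattice meets proper normal subgroups of the ambient group trivially. This is automatic for unipotent subgroups of \(\bG(\Q)\), because \(\bG\) is almost \(\Q\)-simple. A discrete Zariski dense subgroup of a unipotent real group is a lattice in it. So it suffices to find a proper parabolic \(\Q\)-subgroup with unipotent radical \(\bU\) such that
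\begin{equation} \label{eq:goal}
\Delta \cap \bU \ \text{ is Zariski dense in } \bU.
\end{equation}

Fix a maximal \(\Q\)-split torus \(\bS\) with centralizer \(\bZ\). Fix opposite minimal parabolic \(\Q\)-subgroups \(\bB = \bZ\bN\) and \(\bB^-\) containing \(\bS\), where \(\bN\) is the unipotent radical of \(\bB\). Roots are always relative to \(\bS\). The Lie algebra \(\fn\) of \(\bN\) is generated by the root spaces \(\fg_\alpha\) of the simple roots.

The chambers of the building are the minimal parabolic \(\Q\)-subgroups, and we write \(gC\) for the conjugate of a chamber \(C\) by \(g\). The chambers opposite to \(\bB\) are the \(u\bB^-\) with \(u \in \bN(\Q)\). An element \(s \in \St\) is a finite sum \(\sum s(C)\,C\) of chambers whose coefficients add up to zero around each panel. For opposite chambers \(C\) and \(C'\), let \([C,C'] \in \St\) be the class of the apartment containing them, normalized so that \(C'\) has coefficient one. The Solomon--Tits theorem~\cite{Solomon} says that for every chamber \(C\),
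\begin{equation} \label{eq:st}
s = \sum_{C' \text{ opposite to } C} s(C')\,[C,C'].
\end{equation}
We call \(u \in \bN(\Q)\) \emph{active} if \(f[\bB,u\bB^-] \ne 0\).

\begin{lemma} \label{lem:active}
The active elements are Zariski dense in \(\bN\).
\end{lemma}

\begin{proof}
Otherwise the chambers \(u\bB^-\) with \(u\) active lie in a proper closed subvariety \(\Sigma\) of the variety of conjugates of \(\bB\). Choose \(s\) with \(f(s) \ne 0\). By Zariski density, some \(\delta \in \Delta\) moves all of the finitely many chambers of \(s\) off \(\Sigma\). Applying~\eqref{eq:st} to \(\delta s\) with \(C = \bB\) gives \(f(\delta s) = 0\). But \(f(\delta s) = \delta f(s) \neq 0\).
\end{proof}

Now assume \(r < \rank_\R \bG\). Then \(\bZ\) is an almost direct product of \(\bS\) and a \(\Q\)-anisotropic group of positive real rank, so the arithmetic subgroups of \(\bZ\) are infinite. Their Zariski closures all have the same identity component \(\bZ_0 \ne 1\). This is a normal \(\Q\)-subgroup of \(\bZ\), because \(\bZ(\Q)\) is Zariski dense in \(\bZ\) and commensurates the arithmetic subgroups.

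Let \(u\) be active. The group \(\Gamma \cap u\bZ u^{-1}\) fixes the class \([\bB,u\bB^-]\). So by~\eqref{eq:finite}, it contains \(\Delta \cap u\bZ u^{-1}\) with finite index. In other words, \(\Theta_u = u^{-1}\Delta u \cap \bZ\) is an arithmetic subgroup of \(\bZ\).

Let \(\bV\) be the Zariski closure of \(\Delta \cap \bN\). If \(u\) and \(u'\) are active and \(z \in \Theta_u \cap \Theta_{u'}\), then \((uzu^{-1})(u'zu'^{-1})^{-1} \in \Delta \cap \bN\). Since \(\Theta_u \cap \Theta_{u'}\) is arithmetic, we get
\[ (uzu^{-1})(u'zu'^{-1})^{-1} \in \bV \]
for all \(z \in \bZ_0\). By Lemma~\ref{lem:active}, this then holds for all \(u,u' \in \bN\). Taking \(u' = 1\), we see that \(\bV\) contains the commutator group \([\bN,\bZ_0]\), which is normal in \(\bN\).

The group \(\bZ_0\) acts nontrivially on \(\fg_\alpha\) for some simple root \(\alpha\). Otherwise it would centralize \(\fn\), hence also the opposite subalgebra, which is dual to \(\fn\) under the Killing form. These two subalgebras generate the Lie algebra of \(\bG\), so \(\bZ_0\) would be trivial.

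Moreover, the \(\bZ\)-module \(\fg_\alpha\) is irreducible over \(\Q\). Indeed, over \(\overline{\Q}\) it is a sum of pairwise nonisomorphic irreducible modules, one for each absolute simple root restricting to \(\alpha\)~\cite{ABS}, and the Galois group permutes these transitively~\cite[Section~6]{BT}. As \(\bZ_0\) is normal in \(\bZ\), we get \([\operatorname{Lie} \bZ_0, \fg_\alpha] = \fg_\alpha\).

So the Lie algebra of \([\bN,\bZ_0]\) is an ideal of \(\fn\) containing \(\fg_\alpha\). It therefore contains the root spaces of all positive roots that involve \(\alpha\). These span the Lie algebra of the unipotent radical \(\bU\) of a maximal parabolic \(\Q\)-subgroup, and we conclude \(\bU \le \bV\). Since \(\Delta \cap \bN\) has finite index in \(\Gamma \cap \bV\), we obtain~\eqref{eq:goal}.

\section{Proof of Theorem~\ref{thm:thin}\,(ii)}

We keep the notation of Section~\ref{sec:first} and assume \(r = \rank_\R \bG \ge 3\). Then \(\bS\) is a maximal \(\R\)-split torus and \(\bB\) is a minimal parabolic \(\R\)-subgroup. The root system is irreducible, though possibly not reduced.

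We first restrict \(f\) to subgroups of rank one. Fix a simple root \(\alpha\). Let \(\bP_\alpha \supset \bB\) and \(\bP^-_\alpha \supset \bB^-\) be the corresponding opposite parabolic subgroups of semisimple \(\Q\)-rank one. Let \(\bG_\alpha\) be the isotropic almost \(\Q\)-simple factor of \(\bP_\alpha \cap \bP_\alpha^-\). The group \(\bG_\alpha(\R)\) has real rank one and no compact factors. Let \(\bF = \bP_\alpha/\bB\). Then \(\bF(\R)\) is the boundary sphere of the symmetric space of \(\bG_\alpha(\R)\), and \(\bF(\Q)\) is the set of chambers in \(\bP_\alpha\). The apartment of \(\bS\) contains two of these chambers, \(p_0 = \bB\) and another one \(q_0\).

Let \(u \in \bN(\Q)\) and \(\bP' = u\bP_\alpha^- u^{-1}\). Intersecting with the Levi subgroup \(\bP_\alpha \cap \bP'\) gives a bijection \(q \mapsto q'\) from \(\bF(\Q)\) to the chambers in \(\bP'\). The chamber \(q'\) is opposite to \(p \in \bF(\Q)\) if and only if \(p \ne q\), and we have \((uq_0)' = u\bB^-\). Put \([p,q]_u = [p,q']\) for \(p \ne q\), and \([p,p]_u = 0\).

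For \(q \ne t\), the apartment of \([q,t]_u\) contains \(\bP_\alpha\) and \(\bP'\). So any of its chambers that is opposite to \(p\) lies in \(\bP'\). Its chambers in \(\bP'\) are \(t'\) and \(q'\), with coefficients \(1\) and \(-1\). Hence~\eqref{eq:st} with \(C = p\) gives \([q,t]_u = [p,t]_u - [p,q]_u\). Consequently there is a function \(a_u \colon \bF(\Q) \to M\), depending only on \(\bP'\), with
\[ f[p,q]_u = a_u(q) - a_u(p). \]
The element \(u\) is active if and only if \(a_u(up_0) \ne a_u(uq_0)\). We set
\[ D_u = \Delta \cap u\bG_\alpha u^{-1}. \]

\begin{lemma} \label{lem:constant}
Let \(O \subset \bF(\R)\) be a connected open set that is disjoint from the limit set of \(D_u\). Then \(a_u\) is constant on \(O \cap \bF(\Q)\).
\end{lemma}

\begin{proof}
The group \(H = \Gamma \cap u\bG_\alpha u^{-1}\) is a noncocompact lattice acting on a rank one symmetric space \(Y\), and \(\bF(\Q)\) is its set of cusps. By reduction theory, there is an \(H\)-invariant family of open horoballs \(Y_p\) centered at the cusps that covers \(Y\). Only finitely many \(H\)-orbits of pairs \(p \ne q\) have \(Y_p \cap Y_q \ne \emptyset\), and each such intersection is bounded.

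For \(\gamma \in H\), we have \(\gamma[p,q]_u = [\gamma p,\gamma q]_u\). So by~\eqref{eq:finite}, only finitely many \(D_u\)-orbits of these pairs satisfy \(a_u(p) \ne a_u(q)\). The corresponding intersections \(Y_p \cap Y_q\) thus lie in \(D_u K\) for some compact set \(K \subset Y\).

Each \(\xi \in O\) has an open neighborhood in \(Y \cup \bF(\R)\) whose intersection \(Y'\) with \(Y\) is connected and misses \(D_u K\). Sending \(y \in Y' \cap Y_p\) to \(a_u(p)\) defines a locally constant function on \(Y'\), which must be constant. The horoball of any cusp in the neighborhood meets \(Y'\), so \(a_u\) is constant on the cusps near \(\xi\). As cusps are dense, \(a_u\) extends to a locally constant function on \(O\).
\end{proof}

Let \(E_\alpha \le \Delta \cap \bP_\alpha\) be generated by the groups \(D_u\) for all \(u \in \bN(\Q)\). The projection of \(\bP_\alpha\) to its standard Levi subgroup maps \(E_\alpha\) onto a subgroup \(\overline{E}_\alpha\) of \(\bG_\alpha(\R)\). This subgroup is discrete, since the projection of \(\Gamma \cap \bP_\alpha\) is arithmetic.

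\begin{lemma} \label{lem:rankone}
The group \(\overline{E}_\alpha\) is Zariski dense in \(\bG_\alpha\).
\end{lemma}

\begin{proof}
We first show that the limit set of \(\overline{E}_\alpha\) is Zariski dense in \(\bF\). Suppose it lies in a proper closed subvariety \(\Sigma\). The rule \(\pi(u\bB^-) = uq_0\) defines a dominant morphism \(\pi\) from the variety of parabolic subgroups opposite to \(\bB\) to \(\bF\). Choose \(s \in \St\) with \(f(s) \ne 0\).

Being Zariski dense, \(\Delta\) contains an \(\R\)-regular element \(\delta\)~\cite{BL,Prasad}. Such an element fixes two real chambers \(\xi^+\) and \(\xi^-\), and \(\delta^j C \to \xi^+\) for each real chamber \(C\) opposite to \(\xi^-\). After conjugating \(\delta\) in \(\Delta\), we may assume that \(\xi^-\) is opposite to all chambers of \(s\), that \(\xi^+\) is opposite to \(\bB\), and that \(\pi(\xi^+) \notin \Sigma\). Indeed, these are nonempty Zariski open conditions on the conjugating element.

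Let \(O \subset \bF(\R)\) be a connected open neighborhood of \(\pi(\xi^+)\) disjoint from \(\Sigma\). For large \(j\), every chamber \(C\) of \(s_j = \delta^j s\) is opposite to \(\bB\) and has \(\pi(C) \in O\). Expand \(s_j\) by~\eqref{eq:st} at \(\bB\), and group the chambers according to the panel \(\bP' = u\bP^-_\alpha u^{-1}\) containing them. The contribution of one such panel to \(f(s_j)\) is
\[ \sum_{C \subset \bP'} s_j(C)\,\bigl(a_u(\pi(C)) - a_u(p_0)\bigr). \]
This vanishes, because the coefficients add up to zero and \(a_u\) is constant on \(O \cap \bF(\Q)\) by Lemma~\ref{lem:constant}. So \(\delta^j f(s) = f(s_j) = 0\), a contradiction.

In particular, \(\overline{E}_\alpha\) is nonelementary and contains a loxodromic element \(g\). The \(\overline{E}_\alpha\)-orbit of either fixed point of \(g\) is dense in the limit set, hence Zariski dense in \(\bF\). So the Lie algebra \(\fr\) of the Zariski closure of \(\overline{E}_\alpha\) maps onto the tangent spaces of \(\bF\) at both fixed points. As \(\fr\) is \(\operatorname{Ad}(g)\)-invariant, it contains the contracting and the expanding subspace of \(\operatorname{Ad}(g)\). These generate the Lie algebra of \(\bG_\alpha\).
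\end{proof}

Since \(r \ge 3\), some simple root \(\omega\) has two neighbors \(\alpha\) and \(\beta\) in the Dynkin diagram. There is at most one multiple bond, so we may assume that \(\alpha\) is joined to \(\omega\) by a simple bond. Then \(\langle \omega,\alpha^\vee\rangle = -1\), and \(2\alpha\) is not a root.

Let \(\bP = \bU\bL \supset \bB\) be the maximal parabolic subgroup that omits \(\omega\), with unipotent radical \(\bU\) and Levi subgroup \(\bL \supset \bS\). We will show that \(\bU\) satisfies~\eqref{eq:goal}. The isotropic almost \(\Q\)-simple factors \(\bL_1, \bL_2, \dots\) of \(\bL\) correspond to the components of the diagram with \(\omega\) removed. The diagram is a tree, so we may assume that \(\alpha\) belongs to \(\bL_1\) and \(\beta\) belongs to \(\bL_2\). Let \(\Delta_i\) be the group of all elements of \(\Delta \cap \bP\) whose Levi component lies in \(\bL_i\).

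\begin{lemma} \label{lem:levi}
The Levi components of the elements of \(\Delta_i\) are Zariski dense in \(\bL_i\).
\end{lemma}

\begin{proof}
We work over \(\C\). Let \(\mathbf{R} \le \bL_i\) be the Zariski closure and let \(\fr\) be its Lie algebra. For each simple root \(\nu\) of \(\bL_i\), we have \(E_\nu \le \Delta_i\). So by Lemma~\ref{lem:rankone}, the image of \(\mathbf{R} \cap \bP_\nu\) in the Levi quotient of \(\bP_\nu\) contains \(\bG_\nu\).

The identity component \(\bS_i\) of \(\bS \cap \bL_i\) is generated by the images of the coroots \(\nu^\vee\). It follows that \(\mathbf{R} \cap \bS_i\bN\) maps onto \(\bS_i\). Hence \(\mathbf{R}\) contains a conjugate of \(\bS_i\) under \(\bN \cap \bL_i\). Conjugating \(\mathbf{R}\) by an element of \(\bN \cap \bL_i\) does not affect the property above, so we may assume \(\bS_i \le \mathbf{R}\).

Then \(\fr\) is a sum of weight spaces for \(\bS_i\). So the property implies \(\fg_{\pm\nu} \subset \fr\) for all simple roots \(\nu\) of \(\bL_i\). These spaces generate the Lie algebra of \(\bL_i\).
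\end{proof}

Let \(\fa = \bU/[\bU,\bU]\). As an \(\bL\)-module, this is the sum of the root spaces of the roots with \(\omega\)-coefficient one, and it is generated by \(\fg_\omega\) under \(\bN \cap \bL\). The module \(\fa\) has no nonzero \(\bL_2\)-invariants. Indeed, the sum of the nontrivial irreducible \(\bL_2\)-submodules is \(\bL\)-stable, and it contains \(\fg_\omega\) because \(\langle \omega,\beta^\vee\rangle \ne 0\).

Let \(\bV\) now denote the Zariski closure of \(\Delta \cap \bU\), and set \(W = \bU/\bV[\bU,\bU]\). If \(W = 0\), then \(\bV = \bU\) and we are done. Suppose that \(W \ne 0\).

The image of \(\bV\) in \(\fa\) is stable under \(\Delta \cap \bP\). By Lemma~\ref{lem:levi}, it is stable under every \(\bL_i\), and hence under \(\bN \cap \bL\). It is also stable under \(\bS\), since \(\bS\) is generated by the tori \(\bS_i\) and a central torus of \(\bL\) acting by scalars. So all these groups act linearly on \(W\). The weight space \(W_\omega\) is nonzero because it generates \(W\). By complete reducibility, \(W\) has no nonzero \(\bL_2\)-invariants.

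The left action of \(\Delta \cap \bP\) on \(\bP/\bL \cong \bU\) descends to an affine action on \(W\). An element \(\delta = x\ell\) with \(x \in \bU\) and \(\ell \in \bL\) acts by \(w \mapsto c(\delta) + \ell(\delta)w\), where \(\ell(\delta) = \ell\) and \(c(\delta)\) is the image \(\bar{x}\) of \(x\) in \(W\). The subgroup \(\Delta \cap \bU\) acts trivially. Since \(\bL_1\) and \(\bL_2\) commute, we have \([\Delta_1,\Delta_2] \le \Delta \cap \bU\). So the affine actions of \(\Delta_1\) and \(\Delta_2\) commute, which gives
\begin{equation} \label{eq:commute}
(\ell(\delta_2) - 1)\,c(\delta_1) = (\ell(\delta_1) - 1)\,c(\delta_2) \qquad \text{for } \delta_1 \in \Delta_1,\ \delta_2 \in \Delta_2.
\end{equation}

By Lemma~\ref{lem:levi}, the operators \(\ell(\delta_2)\) span a semisimple \(\Q\)-algebra of endomorphisms of \(W\). The operators \(\ell(\delta_2) - 1\) span a two-sided ideal of it that annihilates no nonzero vector. This ideal therefore contains the identity, say \(1 = \sum_j t_j(\ell(\varepsilon_j) - 1)\) with \(t_j \in \Q\) and \(\varepsilon_j \in \Delta_2\). Put \(w_0 = -\sum_j t_j\, c(\varepsilon_j)\). Then~\eqref{eq:commute} gives \(c(\delta_1) = (1 - \ell(\delta_1))w_0\) for all \(\delta_1 \in \Delta_1\). Thus \(\Delta_1\) fixes the point \(w_0 \in W\).

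Write \(u \in \bN\) as \(u = xy\) with \(x \in \bU\) and \(y \in \bN \cap \bL\), and define a surjective morphism
\[ \psi \colon \bN \longrightarrow W, \qquad \psi(u) = y^{-1}(\bar{x} - w_0). \]
For \(u \in \bN(\Q)\), consider the group \(D_u\) attached to the root \(\alpha\). It lies in \(\Delta_1\), so it fixes \(w_0\). It lies in \(x\bL x^{-1}\), so it fixes \(\bar{x}\). Hence its linear parts \(x^{-1}D_u x\) fix the vector \(\bar{x} - w_0\). Equivalently, the subgroup \(u^{-1}D_u u\) of \(\bG_\alpha\) fixes \(\psi(u)\).

The \(\alpha\)-string through \(\omega\) consists of \(\omega\) and \(\omega + \alpha\). So \(W' = W_\omega \oplus W_{\omega+\alpha}\) is a direct summand of the \(\bG_\alpha\)-module \(W\), and \(\alpha^\vee\) acts on it with weights \(-1\) and \(1\). This has two consequences.
\begin{itemize}[leftmargin=7mm]
\item A loxodromic element of \(\bG_\alpha(\R)\) has no eigenvalue of modulus one on \(W'\), so it fixes no nonzero vector there.
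\item A nonzero real \(e \in \fg_{\alpha}\) is part of an \(\mathfrak{sl}_2\)-triple with neutral element \(\alpha^\vee\). So it maps \(W_\omega\) isomorphically onto \(W_{\omega+\alpha}\), and the fixed space of \(\exp e\) in \(W'\) is \(W_{\omega+\alpha}\). For nonzero real \(e \in \fg_{-\alpha}\), the fixed space is \(W_\omega\).
\end{itemize}

Let \(\psi'(u)\) be the component of \(\psi(u)\) in \(W'\), and let \(u\) be active. If \(D_u\) contains a loxodromic element, then \(\psi'(u) = 0\). Otherwise the limit set of \(D_u\) has at most one point, so its complement in the sphere \(\bF(\R)\) is connected. As \(a_u(up_0) \ne a_u(uq_0)\), Lemma~\ref{lem:constant} shows that the limit set is \(\{up_0\}\) or \(\{uq_0\}\). Then \(D_u\) is an infinite subgroup of the stabilizer of this cusp, which is virtually unipotent. Hence \(u^{-1}D_u u\) contains \(\exp e\) for some nonzero \(e \in \fg_{\pm\alpha}\). In either case,
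\[ \psi'(u) \in W_\omega \cup W_{\omega+\alpha}. \]
Both summands of \(W'\) are nonzero, so this union is a proper closed subset of \(W'\). But \(\psi' \colon \bN \to W'\) is surjective, and the active elements are Zariski dense by Lemma~\ref{lem:active}. This contradiction shows that \(W = 0\). So~\eqref{eq:goal} holds, and \(\Delta\) has finite index in \(\Gamma\).

\end{document}
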